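\documentclass[12pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\p}{\bar{p}}
\newcommand{\q}{\bar{q}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\textbf{On the speed of a multi-dimensional\\ cookie random walk}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
We study cookie random walks on $\Z^d$, $d\geq 2$, in an i.i.d.\ environment where each site carries a finite or infinite stack of cookies, each pushing the first coordinate in either direction. We prove that the limiting speed always exists, that it is positive as soon as the walk can escape to the right, and that the fluctuations are then Gaussian. Thus the transient regime with zero speed found on $\Z$ does not occur. We also prove that, in every dimension, the speed is a continuous and non-decreasing function of the cookie distribution. The main tool is a representation of the exit distributions of the walk as a mixture of those of Markov chains.
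\end{abstract}

\bigskip
{\small\noindent{\bf A.M.S. Classification. }60K35, 60K37, 60F15, 60F17}

\section{Introduction}

The excited random walk of Benjamini and Wilson \cite{BW} receives a push to the right whenever it discovers a site of $\Z^d$. Zerner \cite{Z05,Z06} extended the model by placing a whole stack of cookies at each site. On $\Z$, the speed of this cookie random walk is well understood, thanks to the order structure of the line and to a branching process studied by Basdevant and Singh \cite{BS}. Neither tool is directly available when $d\geq2$. The purpose of this paper is to determine, for all $d\geq 2$, when the speed is non-zero and how it depends on the cookies.

We write the sites as $z=(x,y)\in\Z\times\Z^{d-1}$, and call $x$ the \emph{level} and $y$ the \emph{transversal coordinate} of $z$. An environment is a family $\omega=(\omega(i,z))_{i\geq1,z\in\Z^d}$ of numbers in $[0,1]$. Under $\P_{\omega,z}$, the walk $Z_n=(X_n,Y_n)$ starts from $z$. On its $i^{\rm th}$ visit to a site $z'$, it eats the $i^{\rm th}$ cookie there and jumps
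\begin{itemize}
\item to $z'+e_1$ with probability $\omega(i,z')/d$,
\item to $z'-e_1$ with probability $(1-\omega(i,z'))/d$,
\item to each of the other $2d-2$ neighbours with probability $1/(2d)$.
\end{itemize}
Whatever the environment, $Y$ is a lazy simple random walk. Let $\mathcal{M}$ be the set of probability measures on $(0,1)^{\N^*}$, with the topology of weak convergence and the stochastic order. For $\mu\in\mathcal{M}$, we denote by $\P=\P_\mu$ the averaged law of the walk started from the origin when the stacks $\omega(\cdot,z)$ are i.i.d.\ with law $\mu$. The case of $M$ cookies per site with strengths $p_1,\ldots,p_M$ corresponds to the Dirac mass at $\p=(p_1,\ldots,p_M,\frac12,\frac12,\ldots)$.

For such a stack in dimension one, the behaviour of the walk is governed by the total drift $\delta=\sum_i(2p_i-1)$.
\begin{itemize}
\item The walk is transient to the right if and only if $\delta>1$ \cite{Z05,KZ08}.
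\item Its speed is positive if and only if $\delta>2$ \cite{BS,KZ08}. Its fluctuations are not Gaussian when $2<\delta<4$ \cite{KM}.
\item For $p_i\geq\frac12$, the speed is non-decreasing \cite{Z05} and continuous \cite{BS} in $\p$.
\end{itemize}
Much less is known for $d\geq2$; see the survey \cite{KZ13}.
\begin{itemize}
\item With a single cookie $p_1>\frac12$, the speed is positive \cite{BW,Kozma} and a central limit theorem holds \cite{BR,MPRV}. Zerner \cite{Z06} proved transience to the right for non-trivial uniformly elliptic stacks in which no cookie pushes to the left.
\item For a single cookie, van der Hofstad and Holmes \cite{HH} proved by a lace expansion that the speed increases with $p_1$ when $d\geq9$. See also \cite{Pham}.
\item For cookies of both signs, Holmes \cite{Holmes} obtained the existence and continuity of the speed for $d\geq6$, and its monotonicity in the first cookie for $d\geq12$. For the stacks $(p,p',p',\ldots)$ with $p'\leq\frac12\leq p$, he conjectured that the speed exists and is monotone in both parameters for all $d\geq2$. He also asked whether $X$ is recurrent when the speed vanishes.
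\end{itemize}
For uniformly elliptic random walks in random environment, a proof that directional transience implies a non-zero speed when $d\geq2$ appeared recently \cite{OAI}. That theorem concerns walks which are Markov chains given the environment, and it does not cover self-interacting walks. Our first result is the following.

\begin{theo}\label{T1}
Let $d\geq2$ and $\mu\in\mathcal{M}$. There is a constant $v(\mu)$ such that $X_n/n\to v(\mu)$ almost surely, and
\begin{equation*}
v(\mu)>0\quad\Longleftrightarrow\quad\P\{X_n\to+\infty\}>0 .
\end{equation*}
If $v(\mu)=0$, then almost surely $X$ visits every level infinitely often. If $v(\mu)\neq0$, then $n^{-1/2}(Z_{\lfloor nt\rfloor}-ntv(\mu)e_1)_{t\geq0}$ converges in law under $\P$ to a non-degenerate Brownian motion.
\end{theo}

Hence neither of the one-dimensional regimes $1<\delta\leq2$ and $2<\delta<4$ has a counterpart for $d\geq2$. No assumption is made on the number of cookies or on their signs, and uniform ellipticity is not required. Our second result describes how the speed depends on the cookies.

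\begin{theo}\label{T2}
Let $d\geq2$.
\begin{itemize}
\item The function $v$ is non-decreasing on $\mathcal{M}$.
\item The function $v$ is continuous on $\mathcal{M}$.
\item Let $\p\leq\q$ be two distinct deterministic stacks, bounded away from $0$ and $1$. Then $v(\p)<v(\q)$, except possibly when $d\leq7$ and $v(\p)=v(\q)=0$.
\end{itemize}
\end{theo}

For $p,p'\in(0,1)$, these theorems prove the conjecture of Holmes stated above and answer his question. He also conjectured that the speed vanishes for only one value of $p$ when $d\geq3$. We obtain this uniqueness only for $d\geq8$: in lower dimensions we do not exclude that $X$ is recurrent for a whole interval of parameters. Nor do we treat cookies acting on several coordinates.

The proofs rest on one observation. Although the cookie walk is not Markovian, its exit distributions from a domain are a mixture of those of Markov chains, and \emph{the mixture does not depend on the starting point}. We establish this in Section 2, by means of Wilson's cycle popping \cite{Wilson,PW}, and deduce that the monotonicity properties found by Zerner on $\Z$ have analogues in every dimension. Section 3 studies the regeneration structure of the walk and contains the proof of Theorem \ref{T1}. Theorem \ref{T2} is proved in Section 4.

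\section{An associated Markov chain}

We write $T_x=\inf\{n\geq0: X_n=x\}$ and denote by $(\F_n)$ the natural filtration of $Z$. We use the sup norm on $\Z^{d-1}$, with closed balls $B(y,R)$. The letters $c,C$ stand for positive constants which may change from line to line. Integer parts are omitted when they play no role.

Fix a finite set $D\subset\Z^d$ and $\eps\in[0,1)$. Let $N$ be independent of the walk, with $\P\{N\geq n\}=(1-\eps)^n$. Let $Z_*$ be the position of the walk at the minimum of $N$ and of the exit time from $D$. An environment is \emph{static} if $\omega(i,z)$ does not depend on $i$. In a static environment the walk is a Markov chain.

\begin{prop}\label{mix}
For every environment $\omega$, there is a random static environment $\eta$ with $\eta(z)\in\{\omega(i,z),\,i\geq1\}$ such that, for all $z$ simultaneously,
\begin{equation*}
\P_{\omega,z}\{Z_*\in\cdot\}=\mathbb{E}\big[\P_{\eta,z}\{Z_*\in\cdot\}\big].
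\end{equation*}
\end{prop}

\begin{proof}
Place at each $z\in D$ a stack of independent arrows. The $i^{\rm th}$ arrow is a stop sign with probability $\eps$. Otherwise it points to a neighbour of $z$, chosen as prescribed by $\omega(i,z)$. A walk which obeys the $i^{\rm th}$ arrow on its $i^{\rm th}$ visit to each site is the stopped cookie walk.

When the top arrows contain an oriented cycle, we may \emph{pop} it, that is, remove its arrows. We use Wilson's deterministic lemma \cite{Wilson,PW}: if some finite sequence of pops leads to top arrows without cycle, then every maximal sequence of pops is finite and removes the same arrows.

Run the walk from $z$ and pop each loop as soon as it is closed. At any time, the arrows which have been used but not popped are the top arrows along the loop erasure of the path. The walk stops almost surely, because $Y$ is unbounded. The top arrows then lead from $z$ to $Z_*$, and none of these arrows can be popped later. Continuing in the same way from the other sites, we remove all cycles in finitely many pops. Let $\mathcal{A}$ be the array of popped arrows and $\Phi$ the final configuration of top arrows. By Wilson's lemma they do not depend on $z$. So, \emph{for every} $z$, the endpoint $Z_*$ of the walk from $z$ is obtained by following $\Phi$ from $z$.

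Let $\alpha$ be a possible value of $\mathcal{A}$, with $n(z)$ arrows at $z$, and let $\phi$ be a configuration without cycle. The event $\{\mathcal{A}=\alpha,\Phi=\phi\}$ occurs if and only if the stacks begin with $\alpha$ followed by $\phi$. Therefore, given $\mathcal{A}=\alpha$, the probability that $\Phi=\phi$ is proportional to
\begin{equation*}
\prod_{z\in D}\P\{\hbox{arrow number $n(z)+1$ at $z$ equals $\phi(z)$}\}.
\end{equation*}
In a static environment this product does not depend on $\alpha$, so it describes the unconditional law of $\Phi$. Hence the law of $\Phi$ given $\mathcal{A}=\alpha$ is the law of $\Phi$ in the static environment $\eta(z)=\omega(n(z)+1,z)$.
\end{proof}

\begin{prop}\label{mono}
Let $D=(a,b)\times\Lambda$ with $\Lambda\subset\Z^{d-1}$ finite. Let $f(x,y)$ be non-decreasing in $x\in[a,b]$ and constant on each of the levels $a$ and $b$. Then $H_\omega(z)=\E_{\omega,z}[f(Z_*)]$ is non-decreasing in the level of $z$, and non-decreasing in $\omega$.
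\end{prop}

\begin{proof}
By Proposition \ref{mix}, it suffices to prove the first assertion for a static environment. This is done by a standard coupling (compare \cite{HS}). Run the chain in continuous time, with jump rate $1$ and killing rate $\eps/(1-\eps)$. Start two copies with the same transversal coordinate, and let them share their transversal jumps and their killing time. Their horizontal jumps are independent until they meet, and identical afterwards. The copies remain ordered until one of them stops. At that time, either both stop, or the left one is at level $a$, where $f$ is minimal, or the right one is at level $b$, where $f$ is maximal. In each case the final values of $f$ are ordered.

Now let $\omega\leq\omega'$. Consider the walk which uses $\omega'$ during its first $n$ steps and $\omega$ afterwards. Comparing consecutive values of $n$ gives
\begin{equation}\label{hybrid}
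H_{\omega'}(z)-H_\omega(z)=\frac1d\sum_{n\geq0}(1-\eps)^{n+1}\,\E_{\omega',z}\Big[(\omega'-\omega)(i_n,Z_n)\,G_n\Big],
\end{equation}
where $G_n=H_{\omega_n}(Z_n+e_1)-H_{\omega_n}(Z_n-e_1)$. Here $i_n$ is the number of visits to $Z_n$ up to time $n$, and $\omega_n$ is $\omega$ deprived of the cookies eaten at times $0,\ldots,n$. By the first assertion, $G_n\geq0$.
\end{proof}

\begin{cor}\label{cormono}
Let $0<\eps\leq\frac12$ and $H_\omega(z)=\E_{\omega,z}[X_N]$.
\begin{itemize}
\item Both $H_\omega(z)$ and $\E_{\omega,z}[(1-\eps)^{T_b}]$ (for $z$ at a level at most $b$) are non-decreasing in $\omega$ and in the level of $z$.
\item If $\kappa\leq\omega\leq1-\kappa$, then for all $k\geq1$,
\begin{equation}\label{harnack}
H_\omega(z+e_1)-H_\omega(z-e_1)\geq\Big(\frac{\kappa}{3d}\Big)^{k-1}\big(H_\omega(z+e_1)-H_\omega(z-ke_1)\big).
\end{equation}
\end{itemize}
\end{cor}

\begin{proof}
Take $f=x$ or $f=\un_{x=b}$ and let $D$ increase. For (\ref{harnack}), note that the first $k-1$ events of the coupling are left jumps of the left copy with probability at least $(\kappa/3d)^{k-1}$.
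\end{proof}

We now return to the averaged law $\P$. A site is \emph{fresh} if the walk has not yet jumped from it. Given the past, the stacks at the fresh sites are i.i.d.\ with law $\mu$ and independent of the other stacks. This is the only property of $\P$ used in the next two lemmas. Set
\begin{equation*}
\pi(\ell,R)=\P\{T_\ell<T_{-1}\hbox{ and }|Y_n|\leq R\hbox{ for all }n\leq T_\ell\}.
\end{equation*}
The first lemma says that a fresh corridor near the walk is enough to carry it across a strip, whatever the state of the remaining cookies.

\begin{lem}\label{corridor}
For $A\geq1$, there exist $c_A,R_A>0$, depending only on $A$ and $d$, with the following property. Let $\sigma$ be a stopping time and $R\geq1$ an integer. Suppose that $a<X_\sigma<b$ with $b-a\leq\ell$, and that $(a,b)\times B(y_0,2R)$ is fresh at time $\sigma$ for some $y_0\in B(Y_\sigma,AR)$. Let $D=(a,b)\times B(Y_\sigma,(A+2)R)$. Then, given $\F_\sigma$:
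\begin{enumerate}
\item[(i)] with probability at least $c_A\pi(\ell,R)$, the walk leaves $D$ through level $a$ or $b$;
\item[(ii)] if $R\geq R_A$ and $X_\sigma-a>R^2/A$, then with probability at least $c_A\pi(\ell,R)$ it leaves $D$ through level $b$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Proposition \ref{mix}, with $\eps=0$, to the cookies remaining at time $\sigma$. Let $h(z)$ be the probability that the chain in the environment $\eta$, started from $z$, leaves $D$ through level $b$. For $y\in B(y_0,R)$, the mean of $h(a+1,y)$ given $\F_\sigma$ is the corresponding probability for the cookie walk. It is therefore at least $\pi(\ell,R)$.

Start the chain from $Z_\sigma$. Its transversal coordinate is independent of $\eta$. By Donsker's theorem, with probability at least $c_A$ this coordinate enters $B(y_0,R)$ before leaving $B(Y_\sigma,(A+2)R)$, and it does so within $R^2/A$ steps if $R\geq R_A$. Let $y$ be the entrance point. At that moment, either the chain has already reached level $a$ or $b$, or it is at a site where $h\geq h(a+1,y)$. In case (ii) it has not had the time to reach level $a$. We conclude by averaging and using Proposition \ref{mix} again.
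\end{proof}

\begin{lem}\label{lateral}
Suppose that $a<X_\sigma<b$ with $b-a\leq\ell$, and that all the sites with level in $(a,b)$ visited up to time $\sigma$ satisfy $|y|\leq\rho$. Then, for all integers $R,k\geq1$, the conditional probability that $|Y|$ reaches $\rho+6kR$ before $X$ leaves $(a,b)$ is at most $(1-c_3\pi(\ell,R))^k$.
\end{lem}

\begin{proof}
When $|Y|$ first reaches $\rho+6jR$, apply Lemma \ref{corridor}(i) with $A=3$ and with $y_0$ at distance $3R$ further out.
\end{proof}

\begin{lem}\label{tricho}
Almost surely, either $X_n\to+\infty$, or $X_n\to-\infty$, or $X$ visits every level infinitely often.
\end{lem}

\begin{proof}
If a site is visited infinitely often, so are its transversal neighbours. Hence a level which is visited infinitely often is visited at infinitely many distinct sites. Each first visit is followed by a step to the right (resp.\ left) with a fixed positive conditional probability. So both adjacent levels are also visited infinitely often.
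\end{proof}

\section{Study of the regeneration structure}

For a finite path $\gamma=(x_n,y_n)_{0\leq n\leq\tau}$ starting from the origin, let $w(\gamma)>0$ be the probability that the walk begins with $\gamma$. It is a continuous function of $\mu$. We say that $n\in[1,\tau]$ is a \emph{cut time} of $\gamma$ if $x_m<x_n\leq x_k$ whenever $m<n\leq k\leq\tau$. We distinguish two kinds of paths contained in $\{x\geq0\}$.
\begin{itemize}
\item A \emph{block} is a path whose only cut time is $\tau$. Its width is $W=x_\tau$.
\item A \emph{germ} is a path with no cut time. Its width is $W=1+\max x_n$.
\end{itemize}
In both cases we put $\Delta=\max|y_m-y_n|$. Blocks are the analogue of Kesten's irreducible bridges \cite{Kesten}. Every path in $\{x\geq0\}$ is, in a unique way, a concatenation of blocks followed by a possibly trivial germ. We call these pieces its \emph{factors}. Different factors jump from different levels, so $w$ is multiplicative over factors. We also view $w$ as a measure on the set of blocks, and write $w(f)$ for the integral of a function $f$.

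Let $u_n=\P\{T_n<T_{-1}\}$. By Lemma \ref{tricho}, $u_n$ decreases to $u_\infty=\P\{T_{-1}=\infty\}$. The sequence $(u_n)$ is the renewal sequence generated by $w\{W=\cdot\}$. Since it is bounded, $w$ has mass at most $1$. By the renewal theorem,
\begin{equation}\label{renewal}
u_\infty>0\quad\Longleftrightarrow\quad w\hbox{ is a probability and }w(W)<\infty .
\end{equation}
When this holds we have the usual structure \cite{SZ,KZ13}. Given $T_{-1}=\infty$, the walk is a concatenation of i.i.d.\ blocks with law $w$. On $\{\sup X_n=\infty\}$ the infinite path has arbitrarily large cut times, which are called \emph{regeneration times}. After the first of them which follows a given stopping time, the increments are independent of the past and have law $\P\{\,\cdot\,|\,T_{-1}=\infty\}$.

We first deal with the case $u_\infty=0$. For random walks in random environment, the corresponding statement is due to Zerner \cite{Z02}.

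\begin{lem}\label{zero}
If $u_\infty=0$, then $\P\{X_n\to+\infty\}=0$ and $\limsup X_n/n\leq0$ almost surely.
\end{lem}

\begin{proof}
For $x\geq0$ and $K<L$, let $E(x,K,L)$ be the event that $T_{x+L}<\infty$ and $X_n>x$ for all $n\in[T_x+K,T_{x+L}]$. We claim that
\begin{equation}\label{surgery}
\P\{E(x,K,L)\,|\,\F_{T_x}\}\leq C_K\,u_L .
\end{equation}
Indeed, the $K$ steps after $T_x$ form one of finitely many paths $\gamma$. Given $\gamma$, the probability of the event depends only on the jumps made so far from levels larger than $x$, and all of these belong to $\gamma$. This probability is thus the same for a new walk which starts $K$ levels further left, makes $K$ steps to the right and then follows $\gamma$. Such a walk has not gone below its starting level, and (\ref{surgery}) follows. Taking $x=0$ and $L\to\infty$ proves the first assertion.

Fix $J\geq1$. Put $K_1=1$, choose $L_j>K_j$ with $C_{K_j}u_{L_j}\leq1/(2J)$, and put $K_{j+1}=J^2L_j$. Call $x$ bad if $E(x,K_j,L_j)$ occurs for some $j\leq J$. We apply (\ref{surgery}) and Azuma's inequality along each residue class modulo $L_J$. This shows that, almost surely on $\{\sup X_n=\infty\}$, the bad levels have upper density at most $\frac12$.

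A level $x$ which is not bad is visited during each of the intervals $[T_x+K_j,T_{x+L_j})$. So either it is visited $J$ times before $T_{x+L_J}$, or $T_{x+L_j}-T_x>K_{j+1}$ for some $j<J$. Since $\sum_{0\leq x\leq n}(T_{x+L_j}-T_x)\leq L_jT_{n+L_J}$, we get for large $n$
\begin{equation*}
\frac n3\leq T_{n+L_J}\Big(\frac1J+\sum_{j<J}\frac{L_j}{K_{j+1}}\Big)\leq\frac2J\,T_{n+L_J}.
\end{equation*}
As $J$ is arbitrary, $T_n/n\to\infty$.
\end{proof}

Our aim is now to show that large blocks are very rare when $u_\infty>0$. We do so by stopping the walk when it first creates a large factor, and bounding the probability that this factor grows much larger.

Let $R\in[1,\infty]$ and $\ell\geq1$. A block or a germ is \emph{$(R,\ell)$-small} if $\Delta\leq R$ and $W\leq\ell$. Set
\begin{equation*}
r=r(R,\ell)=1-w\{\Delta\leq R,\ W\leq\ell\}\in(0,1),
\end{equation*}
and let $\nu$ be the measure $w$ conditioned on the small blocks. A path \emph{overflows} at the first time at which its initial segment has a factor that is not small. Let $\cO=\cO(R,\ell)$ be the set of germs which overflow at their last step.

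A step can act on the factors in three ways. It may complete the final germ into a block with the same $W$ and $\Delta$, extend this germ, or merge it with the preceding block. Consequently, every element of $\cO$ satisfies $W\leq2\ell$ and $\Delta\leq2R$. Moreover, the paths which overflow at their last step are exactly the concatenations of small blocks followed by an element of $\cO$. So the walk overflows before $T_{-1}$ with probability $w(\cO)/r$, where $w(\cO)=\sum_{o\in\cO}w(o)$.

On $\{T_\ell<T_{-1}<\infty\}$ the walk does overflow, since its path up to time $T_{-1}-1$ is a germ of width larger than $\ell$. It also overflows almost surely on $\{T_{-1}=\infty\}$, because $r>0$. Therefore
\begin{equation}\label{over}
u_\ell\, r(R,\ell)\leq w(\cO(R,\ell))\leq r(R,\ell).
\end{equation}
Summing over the starting level of the overflowing germ, we also get
\begin{equation}\label{late}
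u_\ell-u_n\leq n\,r(\infty,\ell)\qquad\hbox{for }n>\ell .
\end{equation}

For $o\in\cO$, we define a law $\Q_o$ as follows. Let $\gamma_1,\gamma_2,\ldots$ be i.i.d.\ with law $\nu$, and let $\Gamma=\cdots\gamma_2\gamma_1$ be their concatenation, translated so that it ends at the origin. Under $\Q_o$, the walk $Z$ starts from the end of $o$ and moves as if its past were $\Gamma o$. That is, given $\Gamma$, the stacks are independent, each has law $\mu$ conditioned on the jumps of $\Gamma o$ from its site, and the corresponding cookies are removed. We say that $o$ \emph{grows into} a germ $g$ if, for some $k\geq0$, the path $\gamma_k\cdots\gamma_1o$ followed by an initial segment of $Z$ is a translate of $g$.

\begin{lem}\label{transport}
Let $R'\geq R$, $\ell'\geq\ell$ and $\mathcal{G}\subset\cO(R',\ell')$. Then
\begin{equation*}
w(\mathcal{G})\leq r(R,\ell)\sup_{o\in\cO(R,\ell)}\Q_o\{o\hbox{ grows into an element of }\mathcal{G}\}.
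\end{equation*}
\end{lem}

\begin{proof}
Cut $g\in\mathcal{G}$ at the time when it overflows for $(R,\ell)$. This writes $g$ as $k$ small blocks, then a germ $o\in\cO(R,\ell)$, then a path $\chi$. Let $E_g$ be the event that $\gamma_k,\ldots,\gamma_1$ are these blocks and that $Z$ begins with $\chi$. Since $w\leq\nu$ on small blocks, $w(g)\leq w(o)\Q_o(E_g)$. In view of (\ref{over}), it remains to check that the events $E_g$ attached to the same $o$ are disjoint.

Suppose that $E_g$ and $E_{g'}$ both occur, and that $\chi$ is an initial segment of $\chi'$. As $g$ has no cut time, $k$ is the number of blocks of $\Gamma$ whose endpoint lies strictly above the lowest level of $\chi$. The same holds for $k'$ and $\chi'$, so $k\leq k'$. Thus $g$ is the last factor of an initial segment of $g'$. But $g$ is not $(R',\ell')$-small and $g'$ overflows only at its last step. Hence $g=g'$.
\end{proof}

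\begin{lem}\label{pibound}
If $\nu(W)\leq\lambda$, $\nu(\Delta^2)\leq s^2$ and $4nr\leq1$, then $\pi(n,Cs\sqrt n)\geq1/(32\lambda)$, where $C$ depends only on $d$.
\end{lem}

\begin{proof}
For $n\leq k<2n$, the concatenations of $k$ small blocks have total weight $(1-r)^k\geq\frac12$. The transversal displacement of a block is symmetric under $\nu$. By the inequalities of Markov and Kolmogorov, at least half of this weight is therefore carried by paths which stay in $\{|y|\leq Cs\sqrt n\}$ and end at a level in $[n,8\lambda n]$. Summing over $k$ gives a weight at least $n/4$. Those paths which end at a given level define disjoint events, all contained in the event defining $\pi(n,Cs\sqrt n)$.
\end{proof}

Under $\Q_o$, let $\zeta$ be the exit time of $X$ from $(-\ell,4\ell)$. For $K\geq1$, let $E_1$ be the event that a site with $|y|>KR/2$ is visited by $\gamma_\ell\cdots\gamma_1o$, or by $Z$ up to time $\zeta$.

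\begin{lem}\label{E1}
If $\nu(W)\leq\lambda$, $\ell\,\nu(\Delta^2)\leq\lambda R^2$ and $20\,\ell r\leq1$, then $\Q_o(E_1)\leq Ce^{-cK}$, where $c$ and $C$ depend only on $\lambda$ and $d$.
\end{lem}

\begin{proof}
Each coordinate $\xi$ of the transversal displacement of a small block is symmetric and bounded by $R$. Hence $\nu(e^{\xi/R})\leq1+\lambda/\ell$. By Doob's inequality, the path $\gamma_\ell\cdots\gamma_1o$ lies in $\{|y|\leq KR/4\}$ with probability at least $1-Ce^{-cK}$. This path contains all the sites of $\Gamma o$ with level larger than $-\ell$. Since $\pi(5\ell,CR)\geq c$ by Lemma \ref{pibound}, the result follows from Lemma \ref{lateral}.
\end{proof}

\begin{prop}\label{variance}
If $u_\infty>0$, then $w(\Delta^2)<\infty$.
\end{prop}

\begin{proof}
Let $m(R)=w((\Delta\wedge R)^2)$ and $\ell=\ell(R)=R^2/(40\,m(R))$. The function $\ell(R)$ is non-decreasing and tends to infinity. We have $r(R,\ell)\leq m(R)/R^2+w\{W>\ell\}$ and $w(W)<\infty$. So Lemma \ref{E1} applies for all large $R$, with a fixed $\lambda$.

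The germs of $\cO(KR,\ell)$ with $W>\ell$ belong to $\cO(\infty,\ell)$. By (\ref{over}), their weight is at most $w\{W>\ell\}$. The other ones satisfy $W\leq\ell$ and $\Delta>KR$, so $o$ can grow into one of them only on $E_1$. By (\ref{over}) and Lemma \ref{transport},
\begin{equation*}
u_\infty\, w\{\Delta>KR\}\leq w\{W>\ell\}+Ce^{-cK}\big(w\{\Delta>R\}+w\{W>\ell\}\big).
\end{equation*}
We may thus fix $K$ such that, for all large $s$,
\begin{equation*}
K^2\,w\{\Delta>Ks\}\leq\tfrac12\,w\{\Delta>s\}+C\,w\{W>\ell(s)\}.
\end{equation*}
Multiply by $2s$ and integrate over $[R_0,R]$. On this interval $\ell(s)$ is at least $\ell(R_0)$ and at least $s^2/(40\,m(R))$. Hence
\begin{equation*}
m(KR)-m(KR_0)\leq\tfrac12\,m(R)+40\,C\,m(R)\,w\big(W\un_{W>\ell(R_0)}\big).
\end{equation*}
For $R_0$ large, the last term is at most $m(R)/4$. Then $m(R)\leq4m(KR_0)$ for all $R$.
\end{proof}

Let $S=W\vee\Delta^2$ and $r(t)=1-w\{S\leq t\}$, so that $r(t)=r(\sqrt t,t)$ for $t\geq1$. The next proposition is the heart of the proof. Its constants do not depend on $\mu$, and this will also give the continuity of the speed.

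\begin{prop}\label{key}
Let $\varphi$ be a positive, non-increasing and integrable function on $(0,\infty)$, and let $\alpha>0$. There exist $K\geq3$ and $t_0$, depending only on $\varphi$, $\alpha$ and $d$, such that for all $\mu\in\mathcal{M}$ and all $t\geq t_0$,
\begin{equation*}
r(s)\leq\varphi(s)\hbox{ for all }s\leq t\qquad\Longrightarrow\qquad r(K^2t)\leq K^{-2\alpha}r(t).
\end{equation*}
\end{prop}

\begin{proof}
We take $(R,\ell)=(\sqrt t,t)$. All the limits below are uniform in $\mu$ and $o$. For large $t$ we have $\nu\{S>s\}\leq2\varphi(s)$ for every $s$, so $S$ is uniformly integrable under $\nu$. Moreover $t\varphi(t)\to0$. Lemma \ref{pibound} then provides constants $c_0$ and $C_0\geq1$, independent of $K$, such that for $t$ large (depending on $K$),
\begin{equation}\label{ballistic}
u_n\geq\pi(n,C_0\sqrt n)\geq c_0\qquad\hbox{for all }n\leq2K^2t .
\end{equation}
By (\ref{over}) and Lemma \ref{transport}, it suffices to prove that
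\begin{equation}\label{goal}
\limsup_{t\to\infty}\Q_o\{o\hbox{ grows into an element of }\cO(K\sqrt t,K^2t)\}\leq Ce^{-cK}.
\end{equation}

Call a level $x$ \emph{successful} if, after time $T_x$, the walk reaches $x+2K^2t$ before $x-1$. Consider the events
\begin{equation*}
E_2=E_1^c\cap\{X_\zeta=-t\},\qquad E_3=\{X_\zeta=4t\hbox{ and no level of $[2t,4t]$ is successful}\}.
\end{equation*}
Outside $E_1\cup E_2\cup E_3$, we have $X_\zeta=4t$ and some $x\in[2t,4t]$ is successful. A germ of $\cO(K\sqrt t,K^2t)$ has width at most $2K^2t$ and no cut time. So $o$ can grow into it only before time $T_x$. But then this germ satisfies $W\leq6t$ and $\Delta\leq K\sqrt t$, so it is small, which is absurd. By Lemma \ref{E1}, the bound (\ref{goal}) will follow once we know that $\Q_o(E_3)$ and $\Q_o(E_2)$ tend to $0$.

\bigskip
\noindent$\boxed{\Q_o(E_3)\to0}$

\medskip
Test whether level $2t$ is successful. After a failure, test the first level to the right which has not been visited yet, and so on. Each test takes place in a fresh half-space, so it succeeds with probability at least $c_0$. Fix $m\geq1$. By (\ref{late}), a test fails after climbing at least $t/m$ levels with probability at most $2K^2t\varphi(t/m)$. On $E_3$, either this happens for one of the first $m$ tests, or these $m$ tests all fail. Thus
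\begin{equation*}
\Q_o(E_3)\leq(1-c_0)^m+2mK^2t\varphi(t/m).
\end{equation*}
We let $t\to\infty$ and then $m\to\infty$.

\bigskip
\noindent$\boxed{\Q_o(E_2)\to0}$

\medskip
The idea is that a retreating walk must make excursions to the right on every scale, and that there is not enough time for all of them. Fix $\theta>0$. On $E_2$ we have $|Y|\leq K\sqrt t$ up to time $\zeta$. So we can choose $L$ with $\Q_o(E_2\cap\{\zeta>Lt\})\leq\theta$. Let $E=E_2\cap\{\zeta\leq Lt\}$. For $1\leq j<t$, let
\begin{equation*}
g_j=\max\{X_n+j:\ T_{-j}\leq n<T_{-j-1}\}.
\end{equation*}
An excursion of height $g_j$ takes at least $g_j$ steps, hence
\begin{equation}\label{budget}
\sum_{j<t}g_j\leq Lt\qquad\hbox{on }E.
\end{equation}

For $n\geq1$, put $R_n=\lceil C_0\sqrt{2n}\,\rceil$. The \emph{$n$-strips} are the sets of sites with level in $(-(k+1)n,-(k-1)n)$, for $1\leq k\leq t/n-1$. They do not meet $o$. The \emph{$n$-bands} are the disjoint sets $\{|y^{(1)}-5jR_n|\leq2R_n\}$, $j\in\Z$, where $y^{(1)}$ is the first coordinate of $y$. Given $A$, we say that an $n$-strip is \emph{crowded} at a given time if its visited sites, including those of $\Gamma$, meet more than $A$ bands. Let $M_n$ be the number of $n$-strips which are crowded at time $Lt$. We claim that the mean of $M_n$ is at most $\theta t/(4n)$ for every $n$, provided $A$ is large enough.

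Consider first the walk. Split $[0,Lt]$ into intervals of $n$ steps. During each of them, $Z$ meets at most $4$ strips and, on average, at most $C$ bands. So the mean number of strips in which $Z$ meets more than $A/2$ bands is at most $CLt/(nA)$.

Consider next $\Gamma$, and fix a strip. Summing over the possible levels of the endpoint of a block, we see that the strip meets a block with $S>An$ with probability at most
\begin{equation*}
\nu\big((W+2n)\un_{S>An}\big)\leq\nu(S\un_{S>A})+C/A.
\end{equation*}
The blocks which meet the strip are the first $\gamma_i$ to do so and at most $2n$ subsequent ones. By Kolmogorov's inequality, the transversal partial sums of the latter exceed $\sqrt{An}$ with probability at most $C/A$. Outside these two events, $\Gamma$ meets at most $C\sqrt A$ bands inside the strip. The claim follows from the uniform integrability of $S$, and we fix $A$ accordingly.

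Suppose that the $k^{\rm th}$ strip is not crowded at time $T_{-kn}$. Then one of the $A+1$ bands closest to the walk is fresh within this strip. We apply Lemma \ref{corridor}(ii), with $\max(5A+5,9C_0^2)$ in place of $A$, together with (\ref{ballistic}). This gives $c_1>0$ and $n_0$ such that, if $n\geq n_0$, the walk reaches $-(k-1)n$ before $-(k+1)n$ with conditional probability at least $c_1$. In that case $g_j\geq n$ for some $j\in[kn,(k+1)n)$. The outcome is known at time $T_{-(k+1)n}$. Hence, for fixed $n\geq n_0$, Azuma's inequality shows that on $E$, outside an event whose probability tends to $0$ as $t\to\infty$,
\begin{equation}\label{many}
\sharp\{j<t:\ g_j\geq n\}\geq c_1\Big(\frac{3t}{4n}-M_n\Big).
\end{equation}

Let $\mathcal{N}$ consist of $J$ distinct powers of $2$, all larger than $n_0$, where $J>4L/c_1$. By Markov's inequality, $\sum_{n\in\mathcal{N}}nM_n\leq Jt/4$ with probability at least $1-\theta$. If this holds, and if (\ref{many}) holds for all $n\in\mathcal{N}$, then
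\begin{equation*}
2\sum_{j<t}g_j\geq\sum_{n\in\mathcal{N}}n\,\sharp\{j<t:\ g_j\geq n\}\geq\frac{c_1Jt}{2}>2Lt .
\end{equation*}
This contradicts (\ref{budget}). Thus $\limsup\Q_o(E_2)\leq2\theta$, and $\theta$ is arbitrary.
\end{proof}

\begin{cor}\label{moments}
Suppose that $u_\infty>0$ for some $\mu\in\mathcal{M}$. Then $u_\infty>0$ on a neighbourhood $U$ of $\mu$. Moreover, for each $\alpha>0$ there is a constant $C$ such that, on $U$,
\begin{equation*}
r(t)\leq Ct^{-\alpha}\qquad\hbox{and}\qquad w\{\tau>t\}\leq Ct^{-\alpha}\qquad\hbox{for all }t\geq1 .
\end{equation*}
\end{cor}

\begin{proof}
By (\ref{renewal}) and Proposition \ref{variance}, $w(S)<\infty$ under $\mu$. Define, under $\mu$,
\begin{equation*}
\varphi(s)=2s^{-2}\,w\big((S\wedge s)^2\big).
\end{equation*}
This function is non-increasing, its integral is $4w(S)$, and $s^2\varphi(s)$ is non-decreasing. Under $\mu$ we have $r\leq\varphi/2$. Let $K$ and $t_0$ be given by Proposition \ref{key} for $\alpha=2$.

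The quantity $r(s)$ depends only on $\lfloor s\rfloor$ and is upper semicontinuous on $\mathcal{M}$. So the measures for which $r\leq\varphi$ on $(0,K^2t_0]$ form a neighbourhood $U$ of $\mu$. Since $K^{-4}\varphi(t)\leq\varphi(K^2t)$, an induction shows that $r\leq\varphi$ on $(0,\infty)$ for every measure in $U$. Then $u_\infty>0$ on $U$, by (\ref{renewal}). Proposition \ref{key} now applies with any $\alpha$ and gives the bound on $r$.

Finally, blocks of a given width define disjoint events. Therefore
\begin{equation*}
w\{\tau>t\}\leq r(s)+s\,\P\{|Y_n|\leq\sqrt s\hbox{ for all }n\leq t\}\leq r(s)+Cse^{-ct/s},
\end{equation*}
and we take $s=\sqrt t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $u_\infty^-=\P\{T_1=\infty\}$. All the results above have mirror images for the left direction. We first show that $u_\infty$ and $u_\infty^-$ cannot both be positive.

Suppose they are. By Proposition \ref{variance} and Kolmogorov's inequality, $\pi(n,C\sqrt n)\geq c$ for all $n$, and the same holds to the left. So, with probability at least $c$, we have $T_{-n}<T_1$ and $|Y|\leq C\sqrt n$ up to time $T_{-n}$. At that time, apply Lemma \ref{corridor}(ii) with $(a,b)=(-2n,1)$ and $R=\lceil C\sqrt{3n}\,\rceil$. This shows that $\P\{T_{-n}<T_1<\infty\}$ stays bounded away from $0$. That is impossible, since these events decrease to the empty set.

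If $u_\infty=u_\infty^-=0$, then Lemmas \ref{zero} and \ref{tricho} show that $X_n/n\to0$ and that every level is visited infinitely often.

If $u_\infty>0$, then $u_\infty^-=0$, and the same lemmas give $\sup X_n=\infty$ almost surely. After a finite time, the walk is thus a concatenation of i.i.d.\ blocks. By Corollary \ref{moments}, their durations have moments of all orders. Hence
\begin{equation}\label{speed}
\frac{X_n}{n}\longrightarrow v=\frac{w(W)}{w(\tau)}>0 .
\end{equation}
The invariance principle follows from Donsker's theorem for the i.i.d.\ vectors $(W-v\tau,y_\tau)$ and a time change. The limit is non-degenerate because every block has positive weight, so that the support of these vectors spans $\R^d$. The case $u_\infty^->0$ is symmetric.
\end{proof}

\section{Monotonicity and continuity of the speed}

In this section we prove Theorem \ref{T2}. Let $V_\eps=\E[X_N]$. By Theorem \ref{T1} and dominated convergence,
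\begin{equation}\label{abel}
\lim_{\eps\to0}\eps V_\eps=v(\mu).
\end{equation}
By Corollary \ref{cormono}, $V_\eps$ is non-decreasing in $\mu$. This proves the first assertion.

If $v(\mu)\neq0$, the continuity of $v$ at $\mu$ follows from (\ref{speed}). Indeed, each $w(\gamma)$ is continuous, there are finitely many blocks of a given duration, and Corollary \ref{moments} controls the tails uniformly near $\mu$. The next lemma covers the remaining case.

\begin{lem}
If $v(\mu)=0$, then $v$ is continuous at $\mu$.
\end{lem}

\begin{proof}
Let $\psi_\ell=\E[\exp(-(T_\ell\wedge T_{-\ell})/\ell)]$. This is a continuous function on $\mathcal{M}$, and $\psi_\ell(\mu)\to0$ because $v(\mu)=0$. Given $L$, we can thus fix $\ell\geq2$ and a neighbourhood of $\mu$ on which $\psi_\ell<e^{-L}$.

At time $T_x$, the levels $x,x+1,\ldots$ are fresh. Moving the walk $\ell$ levels to the right and using Corollary \ref{cormono}, we obtain
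\begin{equation*}
\E\big[e^{-(T_{x+2\ell}-T_x)/\ell}\,\big|\,\F_{T_x}\big]\leq\psi_\ell .
\end{equation*}
Hence $\P\{T_{2k\ell}\leq Lk\ell\}\leq(e^L\psi_\ell)^k$, which tends to $0$. So $v\leq2/L$ on this neighbourhood. Symmetrically, $v\geq-2/L$ there.
\end{proof}

It remains to prove the strict inequality. From now on the stack $\p$ is deterministic, with values in $[\kappa,1-\kappa]$, and $H_\omega(z)=\E_{\omega,z}[X_N]$. By (\ref{hybrid}), $V_\eps$ is continuously differentiable in $p_i$. Combining this formula with (\ref{harnack}), we find that for every $k\geq1$,
\begin{equation}\label{deriv}
\frac{\partial V_\eps}{\partial p_i}\geq c(k)\sum_{n\geq0}(1-\eps)^n\,\E\big[\un_{i_n=i}\,G_{n,k}\big],
\end{equation}
where $G_{n,k}=H_{\omega_n}(Z_n+e_1)-H_{\omega_n}(Z_n-ke_1)\geq0$.

\begin{lem}\label{strict}
If $v(\p)\neq0$ or $d\geq8$, then $\liminf_{\eps\to0}\eps\,\partial V_\eps/\partial p_i>0$ for every $i$.
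\end{lem}

\begin{proof}
We treat the two cases separately. In the first one we may assume, by symmetry, that $v>0$.

\bigskip
\noindent$\boxed{v>0}$

\medskip
Let $\widehat V=\E[X_N\,|\,T_{-1}=\infty]$. Then $0\leq\widehat V\leq1/\eps$ and $\eps\widehat V\to v$. By (\ref{late}) and Corollary \ref{moments}, $u_n-u_\infty\leq Cn^{-2}$. We first show that, if $\omega$ agrees with $\p$ on all the levels $x,x+1,\ldots$, then
\begin{equation}\label{upper}
H_\omega(x,y)\leq x+\widehat V+C .
\end{equation}
Let $\Sigma\leq1/\eps$ be the supremum of $(H_\omega(x,y)-x)^+$ over all such $\omega$, and take $x=0$. If $T_{-1}<\infty$, let $m$ be the highest level reached before $T_{-1}$. By Corollary \ref{cormono}, moving the walk at time $T_{-1}$ to the fresh level $m+1$ can only increase its expected final level. Thus
\begin{equation*}
\Sigma\leq u_\infty\widehat V+\E\big[(m+1)\un_{T_{-1}<\infty}\big]+(1-u_\infty)\Sigma .
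\end{equation*}
The expectation equals $\sum_n(u_n-u_\infty)<\infty$, which proves (\ref{upper}).

For $x\in[1/\eps,2/\eps]$, let $F_x$ be the event that $T_x<T_{-1}$ and that the walk then makes $i-1$ round trips between $Z_{T_x}$ and $Z_{T_x}+e_2$. Put $\sigma=T_x+2(i-1)$, so that $i_\sigma=i$ on $F_x$. By the law of large numbers, $\E[(1-\eps)^\sigma\un_{F_x}]\geq c$.

A walk started from $Z_\sigma-ke_1$ needs more than $k$ steps to reach the fresh level $x+1$. So (\ref{upper}) gives, for fixed $k$ and small $\eps$,
\begin{equation*}
H_{\omega_\sigma}(Z_\sigma-ke_1)\leq x+1+(1-\eps)^k(\widehat V+C)\leq x+\widehat V+C+1-kv/2 .
\end{equation*}
Next, let $\sigma+1+\rho$ be the first regeneration time from time $\sigma+1$ on. Since $\widehat V\leq1/\eps$,
\begin{equation*}
H_{\omega_\sigma}(Z_\sigma+e_1)\geq x+\widehat V-2\,\E\big[\rho\wedge\eps^{-1}\,\big|\,\F_\sigma,\ X_{\sigma+1}=x+1\big].
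\end{equation*}
If $T_{-1}=\infty$ and $X_{\sigma+1}=x+1$, then $\rho$ is at most the duration of the block which covers level $x$. Therefore
\begin{equation*}
\E\big[(\rho\wedge\eps^{-1})\un_{F_x}\un_{X_{\sigma+1}=x+1}\big]\leq w(W\tau)+\eps^{-1}(u_x-u_\infty)\leq C .
\end{equation*}
The step to the right has conditional probability at least $\kappa/d$. We conclude that, for $k$ large and then $\eps$ small,
\begin{equation*}
\E\big[(1-\eps)^\sigma\un_{F_x}G_{\sigma,k}\big]\geq c\,(kv/2-C)-C\geq1 .
\end{equation*}
Summing over $x$ in (\ref{deriv}) gives the result.

\bigskip
\noindent$\boxed{d\geq8}$

\medskip
Let $\chi_n$ be the smallest $j\geq1$ such that the sets $\{Y_m,\,m<n+j\}$ and $\{Y_m,\,m\geq n+j\}$ are disjoint. Since $Y$ lives in dimension at least $7$, we have $\sup_n\E[\chi_n]<\infty$; see \cite[Lemma 1.1]{BSZ} or \cite[Section 2.1]{Pham}.

Start two walks in $\omega_n$, from $Z_n+e_1$ and from $Z_n-ke_1$. Drive them with the same transversal path $(Y_{n+j})_{j\geq0}$, and use the same uniform variables for their horizontal steps. After $\chi_n$ steps, both only visit horizontal lines on which no cookie had been eaten before. From then on their increments coincide. Hence $G_{n,k}\geq k+1-2\E[\chi_n|\F_n]$.

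As $Y$ is transient, the walk is at a new site with probability bounded below at each time. It follows that $\P\{i_n=i\}\geq c$ for $n\geq2i$. So $\E[\un_{i_n=i}G_{n,k}]\geq c(k+1)-C\geq1$ for $k$ large, and we conclude with (\ref{deriv}).
\end{proof}

Finally, let $\p\leq\q$ with $p_i<q_i$, and suppose that $v(\p)=v(\q)$. By monotonicity, $v$ is constant when the $i^{\rm th}$ coordinate of $\p$ runs through $[p_i,q_i]$. If this constant is non-zero, or if $d\geq8$, then Lemma \ref{strict} applies at every point of this segment. By (\ref{abel}) and Fatou's lemma, the increment of $v$ along the segment is then positive. This contradiction completes the proof of Theorem \ref{T2}.

\end{document}
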